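# A quantitative converse to Kleiner's theorem for all compactly generated groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Perl and Yadin characterised polynomial volume growth of connected locally compact groups by harmonic functions. We prove that an arbitrary compactly generated locally compact group has polynomial growth if and only if the dimension of its space of harmonic functions of growth order $k$ is polynomially bounded in $k$. Otherwise this dimension is eventually at least the number of partitions of $k$. This is new already for finitely generated groups. We also extend the Perl–Yadin theorem on harmonic functions of linear growth to all extensions of almost connected groups by elementary amenable groups.

## 1. Introduction

Let $G$ be a compactly generated locally compact group. Let $K$ be a compact symmetric generating neighbourhood of $1$, with word length $|g|$. A probability measure $\mu$ on $G$ is *admissible* if it is symmetric, its support generates a dense subgroup, and $\int e^{\varepsilon|g|}d\mu<\infty$ for some $\varepsilon>0$. Let $\mathrm{HF}_k=\mathrm{HF}_k(G,\mu)$ be the space of continuous $f:G\to\mathbb R$ with
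$$f(g)=\int f(gs)\,d\mu(s),\qquad |f(g)|\le C_f(1+|g|)^k .$$
Consider the following conditions.

1. $G$ has polynomial growth.
2. $\dim \mathrm{HF}_k<\infty$ for all $k$.
3. $\dim \mathrm{HF}_1<\infty$.
4. $\mathrm{HF}_1$ contains no non-constant positive function.

### Known results

Kleiner [Kl] proved (1)⇒(2) for finitely generated groups. Perl and Szusterman [PS] proved it for all $G$ when $\mu$ has a continuous density. For finitely generated groups of polynomial growth, $\dim\mathrm{HF}_k$ is polynomially bounded in $k$ [HJ, MPTY].

Meyerovitch and Yadin [MY] conjectured that (1)–(3) are equivalent. They proved this for finitely generated groups that are virtually solvable or linear. Perl and Yadin [PY] proved (3)⇒(4)⇒(1) for connected groups, quoting (1)⇒(2) from [PS]. Tointon [To] showed that, for an infinite finitely generated group, the space of *all* harmonic functions is finite dimensional only if the group is virtually cyclic. Finitely generated groups of exponential growth have non-constant positive harmonic functions [AK, Po], but those constructions give no polynomial bound.

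To my knowledge, no condition on the numbers $\dim \mathrm{HF}_k$ was known to characterise polynomial growth among all finitely generated groups.

### New results

Let $\mathrm{part}(k)=e^{(1+o(1))\pi\sqrt{2k/3}}$ be the number of partitions of $k$. Let $\rho(G)$ be the supremum of the Hirsch lengths of the discrete nilpotent quotients of open finite-index subgroups of $G$.

**Theorem A.** *Let $G$ be any compactly generated locally compact group, and let $\mu$ be admissible with a continuous density. The following are equivalent.*

- *(a) $G$ has polynomial growth.*
- *(b) There are $C,D$ with $\dim \mathrm{HF}_k\le Ck^D$ for all $k\ge1$.*
- *(c) $\dim \mathrm{HF}_k<\mathrm{part}(k)$ for infinitely many $k$.*
- *(d) $\dim \mathrm{HF}_k<\infty$ for all $k$, and $\rho(G)<\infty$.*

The density assumption is empty for discrete groups. So every finitely generated group that is not virtually nilpotent has $\dim\mathrm{HF}_k\ge \mathrm{part}(k)$ for all large $k$. Moreover (1)⇔(2) holds whenever $\rho(G)<\infty$. This covers connected groups, where $\rho=0$. It also covers, for example, all finitely generated torsion-by-polycyclic and simple-by-polycyclic groups.

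Let $\mathcal E$ be the smallest class of totally disconnected locally compact (tdlc) groups that contains the finite groups and the abelian ones, and is closed under extensions and directed unions of open subgroups. It contains all discrete elementary amenable groups [Ch]. A group $A$ is *almost connected* if $A/A^0$ is compact.

**Theorem B.** *Suppose $G$ has an almost connected closed normal subgroup $A$ with $G/A\in\mathcal E$. Then (2)⇒(3)⇒(4)⇒(1) for every admissible $\mu$. Hence, by [PS], all four conditions are equivalent when $\mu$ has a continuous density.*

The connected case is the main theorem of [PY]. Theorem B also covers all virtually solvable compactly generated groups and all finitely generated elementary amenable groups.

I do not prove the full Meyerovitch–Yadin conjecture. The implication (3)⇒(1) remains open in general, and (2)⇒(1) remains open when $\rho(G)=\infty$.

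### Methods and credit

Theorem B is proved in §3. Lemma 2 extends constructions of [BBE, BB, MY, PY] to arbitrary metric spaces. Lemma 3 builds on the Bieri–Neumann–Strebel criterion [BNS]; see [BHQ] for locally compact groups and [Kn] for a different treatment of nilpotent quotients.

The core of Theorem A is in §§5–6. We derive Riesz-type inequalities of every order from finite dimensionality. We then use them to show that the kernel of a maximal nilpotent quotient is compact. The rescaling in §5 is a higher-order form of the construction of harmonic cocycles by Mok, Korevaar–Schoen and Shalom (see [Sh]). Positivity in powers of the augmentation ideal was studied by Ozawa [Oz]. Section 6 is inspired by Nelson's integrability theorem [Ne].

## 2. Preliminaries

We use the following known facts.

**(F1)** Admissible measures push forward to quotients, and $\mathrm{HF}_k$ of a quotient embeds in $\mathrm{HF}_k(G,\mu)$. If $H\le G$ is open of finite index, the hitting measure $\mu_H$ is admissible. Restriction $\mathrm{HF}_k(G,\mu)\to \mathrm{HF}_k(H,\mu_H)$ is bijective, and its inverse is expectation at the hitting time, which preserves positivity [BE, Lemma 3.4; MY, Prop. 3.4]. Both operations preserve absolute continuity.

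**(F2)** A non-amenable $G$ has non-constant bounded continuous harmonic functions (see [BE]).

**(F3)** [MPTY, Theorems 1.3, 1.5, Prop. 1.10] Let $\Gamma$ be finitely generated. Let $\mathrm{Pol}^k(\Gamma)$ be the space of functions killed by every product of $k+1$ difference operators.

- For admissible $\mu$, the Laplacian maps $\mathrm{Pol}^k$ onto $\mathrm{Pol}^{k-2}$.
- Let $d_j$ be the rank of $\gamma_j\Gamma/\gamma_{j+1}\Gamma$. Then $\dim \mathrm{Pol}^k$ is the number of monomials of weight at most $k$ in variables of which $d_j$ have weight $j$.
- If $\dim \mathrm{HF}_k(\Gamma,\mu)<\infty$, this space factors through a virtually nilpotent quotient. It restricts to polynomials of degree at most $k$ on a finite-index subgroup.

**(F4)** Suppose $G$ has polynomial growth. Then Haar measure is doubling, and $G$ is quasi-isometric to a simply connected nilpotent Lie group [Lo, Br]. Hence $G$ is compactly presented with polynomially bounded Dehn function. If $G$ is also tdlc, it has a compact open normal subgroup with virtually nilpotent quotient (Gromov, Trofimov, Losert [Lo]).

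**(F5)** Call a finite-dimensional real representation *pure of weight $\chi$*, where $\chi:G\to\mathbb R$ is a continuous homomorphism, if the operators $e^{-\chi(g)}g$ preserve a Euclidean norm. Every continuous finite-dimensional representation of an amenable group has pure composition factors after restriction to some open finite-index subgroup ([Gu]; see [BE, §3]).

We write $(X_n)$ for the $\mu$-random walk. For amenable groups, the following lemma is in [PY].

**Lemma 1.** *For every $G$ and every admissible $\mu$, (3) implies (4).*

*Proof.* Let $V$ be the span of the left translates of a positive $f\in\mathrm{HF}_1$. It is finite dimensional. Let $e_x\in V^*$ be evaluation at $x$, so that $ge_x=e_{gx}$. Put $W=\mathrm{span}\{e_x-e_1\}$, an invariant subspace.

By martingale convergence, $e_{X_n}$ converges almost surely. So if $Y$ is independent of the walk with law $\sum_{j\ge1}2^{-j}\mu^{*j}$, then $X_n(e_Y-e_1)\to0$ in probability. This law has full support, so $\dim W$ independent copies of $e_Y-e_1$ form a basis of $W$ with positive probability. Hence $X_n|_W\to0$ in probability.

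If $W\neq0$, then $\log|\det X_n|_W|\to-\infty$ in probability. This is impossible for symmetric random variables. So $W=0$ and $f$ is constant. ∎

## 3. Harmonic functions of linear growth

A *scaling action* is a continuous action on a non-empty complete metric space $(Y,d)$ such that $d(gy,gy')=e^{-\chi(g)}d(y,y')$, for some non-zero continuous homomorphism $\chi:G\to\mathbb R$. We do not assume that $Y$ is locally compact.

**Lemma 2.** *If $G$ has a scaling action without a global fixed point, then (4) fails.*

*Proof.* Fix $o\in Y$ and put $\xi(y)=\log(1+d(y,o))$. Then
$$|\xi(sy)-\xi(y)|\le \ell(s):=\log\big(e^{|\chi(s)|}+d(so,o)+d(s^{-1}o,o)\big)\le C|s|,$$
and $\ell(s)\to0$ as $s\to1$. The numbers $1+d(sy,o)$ and $e^{-\chi(s)}(1+d(y,o))$ differ by at most $e^{C|s|}$, and both are at least $e^{\xi(y)-C|s|}$. Enlarging $C$, we get
$$|\xi(sy)-\xi(y)+\chi(s)|\le\min\big(C|s|,\,e^{C|s|-\xi(y)}\big).$$
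The exponential moment therefore gives $c>0$ with
$$\int|\xi(sy)-\xi(y)+\chi(s)|\,d\mu(s)\le Ce^{-c\xi(y)}.\tag{3.1}$$

Let $\nu_n$ be the sum of the laws of $X_jo$ for $0\le j<n$, and let $M_n=\int e^{-c\xi}d\nu_n$. With $\mathcal L\psi(y)=\int\psi(sy)\,d\mu(s)-\psi(y)$, we have
$$\int\mathcal L\psi\,d\nu_n=\mathbb E\,\psi(X_no)-\psi(o).\tag{3.2}$$
Since $\int\chi\,d\mu=0$, taking $\psi=\xi$ gives $\mathbb E\,\xi(X_no)\le CM_n$. If $M_n$ were bounded, Jensen's inequality would bound $M_{n+1}-M_n$ away from zero, which is absurd. So $M_n\to\infty$.

Now let $R\ge1$, $\Psi(t)=(R+1-t)_+^2$ and $\psi=\Psi\circ\xi$. Convexity gives
$$\Psi(t+u)-\Psi(t)\ge\Psi'(t)u+\min(u^2,1)\,1_{\{t\le R\}}.$$
By (3.1), $\mathcal L\psi\ge\sigma1_{\{\xi\le R\}}-CRe^{-c\xi}$, where $\sigma=\int\min(\chi^2,1)\,d\mu>0$. As $\psi$ is maximal at $o$, (3.2) yields
$$\nu_n\{\xi\le R\}\le CRM_n.\tag{3.3}$$
Hence, for large $R_0$ and all $n$, we have $\int_{\xi>R_0}e^{-c\xi}d\nu_n\le M_n/2$, and so $\nu_n\{\xi\le R_0\}\ge M_n/2$.

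An element with $\chi>0$ is a contraction and has a unique fixed point. There is no global fixed point, so some conjugate of it has a different fixed point. Enlarge $R_0$ so that both points lie in $\{\xi<R_0\}$. Put $\varphi=\min(1,(R_0+1-\xi)_+)$. Suitable powers $g_1,g_2$ of the two contractions satisfy $\varphi\circ g_1^{-1}+\varphi\circ g_2^{-1}\le\varphi$.

Define $f_n(g)=M_n^{-1}\int\varphi(gy)\,d\nu_n(y)$. Then $f_n(1)\ge1/2$, and by (3.3),
$$0\le f_n(g)\le C(1+|g|),\qquad |f_n(sg)-f_n(g)|\le C\ell(s)(1+|s|+|g|).$$
By (3.2), $|\int f_n(gs)\,d\mu(s)-f_n(g)|\le1/M_n$. Arzelà–Ascoli and dominated convergence give a non-negative subsequential limit $f\in\mathrm{HF}_1$. It is non-constant, because $f(g_1^{-1})+f(g_2^{-1})\le f(1)$ and $f(1)>0$. So $1+f$ violates (4). ∎

Call $G$ *rigid* if every scaling action of every open finite-index subgroup has a fixed point. Rigidity passes to quotients and to open finite-index subgroups. By Lemma 2, (F1) and (F2),
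$$\text{(4) implies that }G\text{ is amenable and rigid.}\tag{3.4}$$

**Lemma 3.** *Let $G$ be rigid and tdlc, and let $N$ be an open normal subgroup with $G/N$ virtually nilpotent. Then $N$ is compactly generated.*

*Proof.* Let $H$ be any compactly generated tdlc group. Choose a compact open subgroup $U$ and a compact symmetric generating set $K_H=UK_HU$. Joining $xU$ to $yU$ when $x^{-1}y\in K_H$ makes $H/U$ a connected locally finite graph. Call a non-zero continuous homomorphism $\chi:H\to\mathbb R$ *connected* if every set $\{\chi\ge a\}$ spans a connected subgraph. Let $m(x,y)$ be the supremum, over paths from $xU$ to $yU$, of the minimum of $\chi$ on the path. Given $\chi$, fix $t\in K_H$ with $\chi(t)>0$.

*Step 1. If $H$ is rigid, every such $\chi$ is connected.* The formula $e^{-m(x,y)}$, for distinct vertices, defines an ultrametric. Its completion carries a scaling action, which has a fixed point. Each ray $xt^nU$ converges to that point and stays in $\{\chi\ge\chi(x)\}$. So $m(xt^n,yt^n)\to\infty$, which proves the claim.

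*Step 2. Let $\pi:H\to\mathbb Z^d$ be a continuous epimorphism. If $\chi_\theta=\langle\theta,\pi\rangle$ is connected for every unit vector $\theta$, then $\ker\pi$ is compactly generated.* Compactness of the sphere, homogeneity and local finiteness give $\delta>0$ and $L$ such that, for every $\theta$:

- every vertex has a neighbour at which $\chi_\theta$ is larger by at least $4\delta$;
- vertices $x,y$ at distance at most $3$ are joined by a path of length at most $L$ on which $\chi_\theta\ge\min(\chi_\theta(x),\chi_\theta(y))-\delta$.

Take a path with ends in $\pi^{-1}(0)$ on which $R=\max\|\pi\|$ is large. Replace each vertex $x$ with $\|\pi x\|\ge R/2$ by the neighbour just described, for $\theta=-\pi x/\|\pi x\|$. All vertices now have $\|\pi\|\le R-3\delta$.

Join consecutive vertices $x,y$ of the new sequence by the short path for $\theta=-\pi x/\|\pi x\|$, taking any $\theta$ if $\pi x=0$. If $\|\pi x\|\ge R/4$, then $\|\pi\|=-\chi_\theta+O(1/R)\le R-\delta$ on this short path. Otherwise the bound $R-\delta$ is trivial.

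By iteration, $\pi^{-1}(0)$ lies in one component of $\{\|\pi\|\le R_0\}$ for some $R_0$. The group $\ker\pi$ acts properly and cocompactly on this component, so it is compactly generated.

*Step 3.* Passing to finite index, assume that $Q=G/N$ is torsion-free nilpotent of class $c$. Steps 1 and 2 settle $c\le1$. For $c\ge2$, let $Z\cong\mathbb Z^d$ be the isolator of $\gamma_cQ$, which is central. Its preimage $H$ in $G$ is compactly generated, by induction on $c$. By Step 2, it suffices to show that each non-zero $\chi:H\to Z\to\mathbb R$ is connected.

Conjugation by $g\in K$ preserves $\chi$ and maps $K_H$ into a fixed compact subset of $H$. Conjugating paths therefore gives
$$|m(gxg^{-1},gyg^{-1})-m(x,y)|\le C|g|\qquad(g\in G,\ x,y\in H),$$
where $|g|$ is the length in $G$.

Suppose that $\chi$ is not connected. Then there are rays $x_n=xt^n$ and $y_n=yt^n$ with $m(x_n,y_n)$ bounded. Fix $g\in H$. The point $gx_ng^{-1}$ stays at bounded distance from $gx_n$, where $\chi\to\infty$, and likewise for $y_n$. So for large $n$,
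$$m(gx_ng^{-1},gy_ng^{-1})=m(gx_n,gy_n)=\chi(g)+m(x_n,y_n).$$
Thus $|\chi(g)|\le C|g|$ on $H$. But $\chi$ is non-zero on some $c$-fold commutator $[g_1,\dots,g_c]$ of elements of $G$. The element $[g_1^n,\dots,g_c^n]$ has length $O(n)$, and $\chi$ takes the value $n^c\chi([g_1,\dots,g_c])$ on it. This is a contradiction. ∎

**Lemma 4.** *Suppose $G$ is rigid and has a finite series of closed normal subgroups whose factors are compact, $\mathbb R^d$ or $\mathbb Z^d$. Then $G$ has polynomial growth.*

*Proof.* The group is amenable. For a non-compact factor $B$, let $B_{\mathbb R}$ be the associated real vector space. By (F5), after passing to finite index we may assume that all the $B_{\mathbb R}$ have pure composition factors.

*Case 1: all weights vanish.* We induct on the length of the series. Let $B$ be the bottom term, so that $G/B$ has polynomial growth. We may assume that $B$ is non-compact. The action on $B_{\mathbb R}$ is block triangular with isometric diagonal blocks, so the norm of $g$ is polynomially bounded in $|g|$.

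By (F4) for $G/B$, an element of $B\cap K^{2n}$ is a product of polynomially many conjugates of elements of a fixed compact subset of $B$, with conjugators of polynomial length. So $B\cap K^{2n}$ has polynomial volume in $B$. Weil's integration formula now shows that $K^n$ has polynomial volume.

*Case 2: some weight is non-zero.* Take the highest factor $A$ in which this happens. Passing to a quotient, assume that $A$ is the bottom term, and put $Q=G/A$. All weights in the series of $Q$ vanish.

We claim that $H^*(Q,V)=0$ in continuous cohomology, for every such $Q$ and every finite-dimensional $V$ whose composition factors are pure of non-zero weights. We induct on the length of the series of $Q$, the trivial group being vacuous. By the long exact sequence we may take $V$ irreducible. Let $B$ be the bottom term of $Q$. Then $V^B$ is $0$ or $V$.

- If $V^B=0$, then $H^*(B,V)=0$. This is standard for compact $B$. For abelian $B$ it holds because $V$ is a semisimple $B$-module and central elements act trivially on cohomology.
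- If $V^B=V$, then $H^j(B,V)=\mathrm{Hom}(\Lambda^jB_{\mathbb R},V)$, with $B_{\mathbb R}=0$ for compact $B$. The induction hypothesis applies to these $Q/B$-modules.

The groups $H^j(B,V)$ are finite dimensional and Hausdorff, so the Hochschild–Serre spectral sequence [Gt, Ch. III] applies and proves the claim.

Applied to $\mathrm{Hom}(V_1,V_2)$, the claim shows that extensions between pure modules of different weights split. So $A_{\mathbb R}$ has a non-zero pure quotient $V$ of non-zero weight. Since $H^2(Q,V)=0$, the equivariant map $A\to V$ extends to a continuous cocycle $G\to V$. The resulting affine action is a scaling action in which $A$ acts by non-trivial translations. This contradicts rigidity. ∎

**Lemma 5.** *If $G$ is amenable and rigid and $G/G^0$ has polynomial growth, then so does $G$.*

*Proof.* By (F4), $G/G^0$ has a series as in Lemma 4. By the Gleason–Yamabe theorem, the quotient of $G^0$ by its maximal compact normal subgroup is a Lie group. Its radical is cocompact, by amenability. Refine the closed derived series of the radical by the maximal tori of its factors. This gives a characteristic series of $G^0$ with compact and vector factors, and Lemma 4 applies. ∎

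**Proof of Theorem B.** By Lemma 1, only (4)⇒(1) remains. The subgroup $A/G^0$ is compact. So by (3.4) and Lemma 5, it suffices to show that a rigid compactly generated $G\in\mathcal E$ has polynomial growth.

Call a closed normal subgroup $N$ *large* if $G/N$ has polynomial growth. By (F4) and Lemma 3, a large subgroup is cocompact in a compactly generated one, so it is compactly generated. We claim:

*If $N$ is large, $E\in\mathcal E$, and $\varphi:N\to E$ is a continuous homomorphism, then $\ker\varphi$ contains a large subgroup.*

If $E$ is abelian, take $N'=\overline{[N,N]}$. The group $N/N'$ has a characteristic compact subgroup with quotient $\mathbb Z^d$. So $N'$ is large by (F4) and Lemma 4.

If $E$ is finite, let $N'$ be the intersection of the $G$-conjugates of $\ker\varphi$. Then $N/N'$ embeds abstractly in a power of $E$, so it is locally finite. A compactly generated tdlc group is the product of a finitely generated subgroup and a compact open subgroup. So $N/N'$ is compact, and $N'$ is large.

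The claim passes to extensions by applying it twice. It passes to directed unions of open subgroups because $N$ is compactly generated. This proves the claim. Applied to the identity map of $G$, it shows that the trivial subgroup is large. ∎

## 4. Theorem A: reductions

**(a)⇒(b).** We run the argument of [PS] with radius ratio $1+1/k$, as in [CM]. Put $|\nabla f|^2(x)=\int|f(xs)-f(x)|^2d\mu(s)$. As in [PS, §2], we may assume that the density is bounded below on $K^2$. It is shown there that, for $f\in\mathrm{HF}_k$ and the ball $B=B(r)$ about $1$ with mean value $f_B$,
$$\int_B|f-f_B|^2\le Cr^2\!\int_{3B}|\nabla f|^2,\qquad \int_B|\nabla f|^2\le \frac C{r^{2}}\int_{3B}f^2+C_kC_f^2e^{-cr}.$$
Here $C$ is independent of $k$. By translation the same holds for balls centred at $x$, with $C_f$ multiplied by $(1+|x|)^k$.

Let $V\subset\mathrm{HF}_k$ have finite dimension $n$. Put $q_R(f)=\int_{B(R)}f^2$ and $\beta=1+1/k$. We have $\det q_R=O(R^{(2k+d)n})$, where $d$ is the growth degree. So there are arbitrarily large $R$ with $\det q_{\beta R}\le\beta^{(2k+d+1)n}\det q_R$. For such $R$, we have $q_{\beta R}\le\Lambda q_R$ on a subspace $V'$ of dimension at least $n/2$, where $\Lambda=e^{2d+6}$.

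Let $\varepsilon\le1/6$. By doubling, cover $B(R)$ by $J\le C(k/\varepsilon)^D$ balls of radius $r=\varepsilon R/k$ whose triples have bounded overlap. Suppose $f\in V'$ has mean zero on each of them. Apply the first inequality to these balls. Then apply the second to a similar cover of $B(R+3r)$ by balls of radius $R/(6k)$. This gives
$$q_R(f)\le C\varepsilon^2q_{\beta R}(f)+o(1)\,q_R(f)\le(C\varepsilon^2\Lambda+o(1))\,q_R(f),$$
where $o(1)\to0$ as $R\to\infty$, uniformly on $V$. For small $\varepsilon$, independent of $k$, this forces $f=0$. So $n\le2J$.

**(b)⇒(c)** is clear.

**(c)⇒(d).** The spaces $\mathrm{HF}_k$ increase with $k$, so all are finite dimensional. Fix $k$ with $\dim\mathrm{HF}_k<\mathrm{part}(k)$. Let $Q$ be a discrete torsion-free nilpotent quotient of an open finite-index subgroup. If its class were at least $k$, then $d_1,\dots,d_k\ge1$, and (F1) and (F3) would give
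$$\dim\mathrm{HF}_k\ge\dim\mathrm{Pol}^k(Q)-\dim\mathrm{Pol}^{k-2}(Q)\ge\mathrm{part}(k).$$
So the class is less than $k$. Also $d_j\le d_1^j$ and $d_1\le\dim\mathrm{HF}_1$. Hence $\rho(G)<\infty$.

**(d)⇒(a).** Here we need only that $\mu$ is absolutely continuous. By Lemma 1 and (3.4), $G$ is amenable and rigid. By Lemma 5 we may assume that $G$ is tdlc. By (F1) we may also assume that there is an open normal subgroup $N$ such that $Q=G/N$ is torsion-free nilpotent of Hirsch length $h=\rho(G)$. We claim:
$$\text{every }f\in\mathrm{HF}_m(G,\mu)\text{ is lifted from }\mathrm{Pol}^m(Q).\tag{4.1}$$

The representation of $G$ on $\mathrm{HF}_m$ is continuous and finite dimensional, so its kernel is open. By (F3), $\mathrm{HF}_m$ factors through a discrete virtually nilpotent quotient $\Gamma$, which we may assume maps onto $Q$. It restricts to polynomials of degree at most $m$ on a torsion-free nilpotent subgroup $\Gamma_0\le\Gamma$ of finite index.

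By maximality of $h$, the map $\Gamma\to Q$ has finite kernel. So $\Gamma_0$ embeds in $Q$ with finite index and has the same ranks $d_j$. Now (F1) and (F3) give $\dim\mathrm{HF}_m\le\dim\mathrm{Pol}^m(Q)-\dim\mathrm{Pol}^{m-2}(Q)$. The harmonic elements of $\mathrm{Pol}^m(Q)$ already form a space of this dimension, which proves (4.1).

It remains to prove that **$N$ is compact**. We keep this setting in §§5–6.

## 5. Riesz inequalities of all orders

### 5.1. The augmentation ideal

Let $\mathcal A$ be the convolution algebra of real measures $x$ on $G$ for which all the norms $\|x\|_{(m)}=\int(1+|g|)^m\,d|x|$ are finite. We identify $g$ with $\delta_g$. Inversion induces an involution $*$. The algebra acts on real $L^2(G)$ by left convolution, and $\|x\|$ denotes the operator norm. Let $I$ be the ideal of measures of total mass zero, with algebraic powers $I^m$ and $I^0=\mathcal A$. Put $\Delta=1-\mu$.

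Choose a compact open subgroup $U\le N$, with Haar probability measure $m_U$. We may assume that $K=UKU=SU$ with $S\subset K$ finite. Put $\partial_s=s-1$ for $s\in S$, and $\partial_0=1-m_U$. Write $\partial^\alpha$ for a product of $|\alpha|$ of these elements.

Every $g$ can be written $s_1\cdots s_nu$ with $n\le|g|$, $s_j\in S$ and $u\in U$, where the $s_j$ depend only on $gU$. Then
$$g-1=\sum_js_1\cdots s_{j-1}\partial_{s_j}+s_1\cdots s_n(u-1)\partial_0 .$$
Integrating gives $x=x(G)+\sum_ix_i\partial_i$ with $\|x_i\|_{(k)}\le C_k\|x\|_{(k+1)}$. Hence $I^m=\sum_{|\alpha|=m}\mathcal A\partial^\alpha$. Iterating gives
$$x=\sum_{|\alpha|<m}c_\alpha(x)\partial^\alpha+\sum_{|\alpha|=m}x_\alpha\partial^\alpha,$$
where $c_\alpha(x)=\int c_\alpha(g)\,dx(g)$ is a scalar, and $|c_\alpha(x)|$ and $\|x_\alpha\|_{(0)}$ are at most $C_m\|x\|_{(m)}$.

So $\mathcal A/I^m$ is finite dimensional, and the quotient map commutes with integration. If $x\in I^m$, the first sum lies in a fixed finite-dimensional subspace of $I^m$. Therefore every $x\in I^m$ can be written
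$$x=\sum_{|\alpha|=m}x'_\alpha\partial^\alpha,\qquad\|x'_\alpha\|_{(0)}\le C_m\|x\|_{(m)}.\tag{5.1}$$

The idempotent $\partial_0$ lies in every $I^m$. So the homomorphism from $G$ to the torsion-free nilpotent group $1+I/I^m$ kills $U$. By maximality of $h$, the image of $N$ is finite, hence trivial. Thus
$$n-1\in I^m\qquad\text{for all }n\in N\text{ and all }m.\tag{5.2}$$

The graded algebra $\mathcal G=\bigoplus_jI^j/I^{j+1}$ is generated by $\mathcal G_1$. The class $v(g)\in\mathcal G_1$ of $g-1$ is additive in $g$, so $*$ acts on $\mathcal G_1$ as $-1$. Iterated Lie brackets of the $v(g)$ are represented by iterated group commutators minus $1$. Let $c\ge1$ bound the class of $Q$. By (5.2), $\mathcal G_1$ generates a nilpotent Lie algebra of class at most $c$.

Finally, $v(\operatorname{supp}\mu)$ spans $\mathcal G_1$. So $\Delta$ lies in $I^2$, with class
$$D=\tfrac12\int v(g)^*v(g)\,d\mu(g)=\sum_jY_j^*Y_j$$
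for some basis $(Y_j)$ of $\mathcal G_1$.

### 5.2. An algebraic lemma

**Lemma 6.** *Let $\mathcal G$ be a graded real $*$-algebra generated by finitely many elements $Y_j=-Y_j^*$ of degree one. Assume that they generate a nilpotent Lie algebra of class at most $c$, and put $D=\sum Y_j^*Y_j$. Let $m\equiv1\pmod{c!}$. Let $\varphi$ be a $*$-invariant linear functional on $\mathcal G_{2m}$ such that $\varphi(x^*x)\ge0$ for $x\in\mathcal G_m$ and $\varphi(\mathcal G_{2m-2}D)=0$. Then $\varphi=0$.*

*Proof.* We induct on the dimension of the Lie algebra, the zero case being trivial. Take a non-zero homogeneous central element $z=-z^*$ of the Lie algebra, of degree $d\le c$. Write $m=kd+1$. Call $x\in\mathcal G_m$ *null* if $\varphi(x^*x)=0$. By Cauchy–Schwarz, $\varphi(\mathcal G_mx)=0$ for null $x$.

We have $\sum_j\varphi\big((Y_jz^k)^*Y_jz^k\big)=\pm\varphi(z^{2k}D)=0$. So each $Y_jz^k$ is null, and $\varphi$ vanishes on $z^k\mathcal G\cap\mathcal G_{2m}$.

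Suppose that $\varphi$ vanishes on $z^i\mathcal G\cap\mathcal G_{2m}$, where $2\le i\le k$. Since $2(i-1)\ge i$, every element of $z^{i-1}\mathcal G_{m-(i-1)d}$ is null. Hence $\varphi$ vanishes on $z^{i-1}\mathcal G\cap\mathcal G_{2m}$.

So $\varphi$ descends to $\mathcal G/z\mathcal G$, and the induction hypothesis applies. ∎

### 5.3. The inequalities

**Proposition 7.** *For every $k$ there are $m$ and $C$ such that*
$$\|xu\|\le C\|x\|_{(m)}\|\Delta^ku\|\qquad(x\in I^m,\ u\in L^2(G)).$$

*Proof.* Let $E_\lambda$ be the spectral projection of $\Delta$ for $[0,\lambda]$. Put $a_j(\lambda)=\max_{|\alpha|=j}\|\partial^\alpha E_\lambda\|$. By (5.1) and $I^*=I$,
$$\|xE_\lambda\|\le C_j\|x\|_{(j)}\,a_j\quad(x\in I^j),\qquad\|E_\lambda xE_\lambda\|\le C_x\,a_ia_j\quad(x\in I^{i+j}).\tag{5.3}$$
Fix $m>\max(2k,2)$ with $m\equiv1\pmod{c!}$. We shall prove that
$$a_m(\lambda)\le C\lambda^{m/2}\qquad(\lambda>0).\tag{5.4}$$
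This gives the proposition: split $u$ into dyadic spectral pieces, apply (5.3), and use $\sum_j2^{-j(m/2-k)}<\infty$.

Suppose instead that $a_m(\lambda_n)/\lambda_n^{m/2}\to\infty$. Then $\lambda_n\to0$. Below, $a_j$ means $a_j(\lambda_n)$, and limits are taken along a non-principal ultrafilter.

By (5.3), $a_j^2\le Ca_{j-1}a_{j+1}$. Since $a_0\le1$, this log-convexity gives $a_j\le Ca_m^{j/m}$ for $j\le m$. Hence
$$\lambda_na_{m-2}/a_m\to0.\tag{5.5}$$

Next we show that
$$a_{m+1}/a_m\to0.\tag{5.6}$$
Let $u_n,v_n$ be unit vectors with $E_{\lambda_n}u_n=u_n$. Define $\psi(x)=\lim\langle xu_n,v_n\rangle/a_m$ for $x\in I^m$. It suffices to show that every such $\psi$ vanishes on $I^{m+1}$. We have $|\psi(x)|\le C\|x\|_{(m)}$. Also $\psi(x\mu)=\psi(x)$, because $\lambda_n\to0$.

Fix $x\in I^m$ and put $f(g)=\psi(xg)=\psi(xg\mu)$. Since $\mu$ is absolutely continuous, $g\mapsto g\mu$ is continuous in $\|\cdot\|_{(m)}$. Hence $f$ is continuous, $|f(g)|\le C(1+|g|)^m$, and Bochner integration gives
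$$\int f\,dy=\psi(xy\mu)=\psi(xy)\qquad(y\in\mathcal A).$$
Taking $y=g\mu$ shows that $f\in\mathrm{HF}_m$. By (4.1), $f$ annihilates $I^{m+1}$. So $\psi(I^{2m+1})=0$.

Suppose that $\psi(I^{j+2})=0$ for some $j\ge m$, and let $y\in I^j$. Then $g\mapsto\psi((g-1)y)$ is a homomorphism to $\mathbb R$. It is bounded, because $G$ acts isometrically on $L^2(G)$, so it is zero. The elements $(g-1)y$ span $I^{j+1}$ modulo $I^{j+2}$, so $\psi(I^{j+1})=0$. Descending on $j$ proves (5.6).

Finally choose unit vectors $u_n=E_{\lambda_n}u_n$ with $\max_{|\alpha|=m}\|\partial^\alpha u_n\|\ge a_m/2$. Put
$$\varphi(x)=\lim\langle xu_n,u_n\rangle/a_m^2\qquad(x\in I^{2m}).$$
This is finite by (5.3), and it is non-zero. By (5.3) and (5.6) it vanishes on $I^{2m+1}$, so it is a functional on $\mathcal G_{2m}$. It is $*$-invariant and non-negative on squares. For $x\in I^{2m-2}$,
$$|\langle x\Delta u_n,u_n\rangle|\le C_x\lambda_na_{m-2}a_m .$$
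So $\varphi(\mathcal G_{2m-2}D)=0$ by (5.5). This contradicts Lemma 6. ∎

## 6. The kernel is compact

We construct a non-zero $N$-invariant vector in $L^2(G)$.

Choose a series $N=G_0<G_1<\dots<G_h=G$ with $[G,G_i]\le G_{i-1}$ and $G_i/G_{i-1}\cong\mathbb Z$, generated by $y_i\in G_i$. Each $q\in Q$ has a unique representative $\sigma(q)=y_1^{k_1}\cdots y_h^{k_h}$. Mal'cev coordinates grow polynomially. So we can fix $d\ge1$ such that, in each $G/G_j$, an element of length $n$ has coordinates $O(n^d)$.

Put $b=2d+1$ and $p=(d+2)b+2$. For a large integer $T$, define
$$L_i=T^{p^{h-i}},\qquad P=\frac{1+\mu}2,\qquad \phi_i=\frac1{L_i}\sum_{0\le k<L_i}y_i^k,\qquad \Phi_i=\phi_1\cdots\phi_i,\qquad A_i=P^T\Phi_i,$$
with $\Phi_0=1$. Thus $L_h=T$ and $L_{i-1}=L_i^p$.

For $x\in\mathcal A$ and $q\in Q$, let $x_q$ be the restriction of $x$ to the coset $q$. Put
$$\|x\|_*=\sum_{q\in Q}\|x_q\|.$$
This norm is submultiplicative and at most the total variation. It is unchanged by multiplication by group elements. Also $\|x_q\|\le\|x\|$, because $x_q$ consists of the blocks $L^2(q')\to L^2(qq')$ of $x$.

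### 6.1. Approximate commutation

An *$r$-core* is a product, in any order, of between $T-r$ and $T$ factors $P$ and at most $r$ group elements. In the next lemma, $\lesssim$ hides a factor that is independent of $T$ and polynomial in the lengths of the group elements involved, including those in the core. The polynomial may depend on $r$, and on $k$ in (6.1).

**Lemma 8.** *Let $W=W'W''$ be an $r$-core, split at any place, and let $s\in G$. For every $k$,*
$$\|W'(n-1)W''\|_*\lesssim T^{-k}\qquad(n\in N).\tag{6.1}$$
*Moreover, for $0\le i\le h$:*

- $(S_i)$ $\ \|W'(g-1)W''\Phi_i\|_*\lesssim1/L_i$ *for $g\in G_i$;*
- $(E_i)$ $\ \|W(s\Phi_i-\Phi_is)\|_*\lesssim1/L_i$;
- $(C_i)$ $\ \|W\Phi_i\,sgs^{-1}-gW\Phi_i\|_*\lesssim T/L_i$ *for $g\in G_{i+1}$, if $i<h$.*

*Proof.* We first prove (6.1) in operator norm. One of $W',W''$ contains a block $P^t$ with $t\ge(T-r)/(r+2)$. Taking adjoints if necessary, assume that it is $W''$.

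By Proposition 7, for each $k$ there is $k'$ with $\|\Delta^{k'}gu\|\lesssim\|\Delta^ku\|$ for $g\in G$. By Proposition 7 and (5.2), $\|(n-1)u\|\lesssim\|\Delta^ku\|$ for every $k$. Also $P=1-\Delta/2$ is a positive contraction commuting with $\Delta$. We apply these facts successively to the factors to the left of the block and obtain
$$\|W'(n-1)W''\|\lesssim\|\Delta^kP^t\|\lesssim T^{-k}.$$

Let $\ell$ be the total length of the group elements involved. Outside the ball of radius $T^2+\ell$, the measure $W'(n-1)W''$ has variation at most $2T\mu\{|g|>T\}$. That ball meets polynomially many cosets of $N$. Since $k$ is arbitrary, (6.1) follows. This gives $(S_0)$, and $(E_0)$ is trivial.

Assume $(S_i)$ and $(E_i)$ for all $r$, with $i<h$. Let $g\in G_{i+1}$. For $t\in G$ we have $gt-tg=(g't'-t')$ with $t'=tg$ and $g'=gtg^{-1}t^{-1}\in G_i$. Move $g$ through $W''$ one factor at a time, writing a factor $P$ as $\int t\,dP(t)$. Each error is controlled by $(S_i)$ for an $(r+2)$-core, and $P$ has all moments. Therefore
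$$\|(W'gW''-Wg)\Phi_i\|_*\lesssim T/L_i.\tag{6.2}$$
Using (6.2), $(S_i)$ and $(E_i)$ in turn,
$$gW\Phi_i\approx Wg\Phi_i\approx Wsgs^{-1}\Phi_i\approx W\Phi_i\,sgs^{-1},$$
with errors $\lesssim T/L_i$. This is $(C_i)$.

Put $y=y_{i+1}$, $\phi=\phi_{i+1}$ and $B=W\Phi_i$. Write $g=g''y^k$ with $g''\in G_i$. Both $|k|$ and $|g''|$ are polynomially bounded in $|g|$. By (6.2), $(S_i)$ and $(E_i)$, we have $W'(g-1)W''\Phi_i\approx B(y^k-1)$ with error $\lesssim T/L_i$. Since $\|(y^k-1)\phi\|_*\le2|k|/L_{i+1}$, we get $(S_{i+1})$.

Iterating $(C_i)$ gives $\|Bsy^js^{-1}-y^jB\|_*\lesssim jT/L_i$ for $j\ge0$, with implied factor independent of $j$. We average over $j$, and use the result for both $s$ and $1$. This gives $Bs\phi s^{-1}\approx\phi B\approx B\phi$, with errors $\lesssim L_{i+1}T/L_i\le1/L_{i+1}$. Together with $(E_i)$, we get $Ws\Phi_{i+1}\approx Bs\phi\approx B\phi s$. This is $(E_{i+1})$. ∎

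### 6.2. Long words

Let $\Sigma=\{g\,\sigma(gN)^{-1}:g\in K\}$, a compact subset of $N$. An *$i$-word* is a word in $\Sigma\cup\{y_1^{\pm1},\dots,y_i^{\pm1}\}$ with at most $L_0^b$ letters from $\Sigma$ and at most $L_j^b$ letters $y_j^{\pm1}$ for each $j$. For an $i$-word $w$, put $w^\flat=y_i^{k_i}\cdots y_1^{k_1}$, where $k_j$ is the exponent sum of $y_j$ in $w$. From now on, implied constants are independent of $T$ and $w$.

**Lemma 9.** *If an $h$-word $w$ represents an element of $N$, then $\|(w-1)A_h\|_*=O(1/T)$.*

*Proof.* For $w\in G$ put
$$\kappa_i(w)=\max_s\|A_i\,sws^{-1}-wA_i\|_*,\qquad s\in\{1,y_1^{\pm1},\dots,y_h^{\pm1}\}.$$
Then $\kappa_i(ww')\le\kappa_i(w)+\kappa_i(w')$. We prove by induction on $i$ that every $i$-word satisfies
$$\kappa_i(w)=O(1/L_i),\qquad\|(w-w^\flat)A_i\|_*=O(1/L_i).\tag{6.3}$$
For $i=0$, this follows from (6.1) and subadditivity.

Let $i\ge1$, and write $A=A_{i-1}$, $\kappa=\kappa_{i-1}$ and $y=y_i^{\pm1}$. By $(C_{i-1})$, $\kappa(y)=O(T/L_{i-1})$. An $i$-word is a product of $O(L_i^b)$ factors, each a letter $y_i^{\pm1}$ or an $(i-1)$-word. Hence every $i$-word has
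$$\kappa(w)=O(\eta),\qquad\text{where }\eta=L_i^{b+1-p}.$$
Consequently, with errors $O(\eta)$,
$$wyA\approx wAy\approx A(ywy^{-1})y=Ayw\approx yAw\approx ywA.\tag{6.4}$$
In particular $wA$ commutes with $y$ up to $O(\eta)$, and so with $\phi_i$ up to $O(L_i\eta)$. The same holds for $A$. Thus
$$wA\phi_i\approx\phi_iwA\approx\phi_iA\,sws^{-1}\approx A\phi_i\,sws^{-1}$$
with errors $O(L_i\eta)=O(1/L_i)$. This is the first half of (6.3).

For the second half, move the letters $y_i^{\pm1}$ to the front of $w$, starting with the leftmost. Each move replaces a word $uw_1yv$ by $uyw_1v$, where $w_1$ and $v$ are $i$-words. By (6.4),
$$\|u(w_1y-yw_1)vA\|_*\le2\kappa(v)+\|(w_1y-yw_1)A\|_*=O(\eta).$$
There are at most $L_i^b$ moves, so the total error is $O(L_i^{2b+1-p})=O(1/L_i)$. We arrive at $y_i^{k_i}w'$, where $w'$ is an $(i-1)$-word. Apply the induction hypothesis to $w'$ and multiply on the right by $\phi_i$. This proves (6.3).

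Now suppose that $w$ represents an element of $N$. Then $k_h=0$. For $j<h$, the element $y_j$ is central in $G/G_{j-1}$. In that group, $y_j^{-k_j}$ therefore equals a word of length $O(L_{j+1}^b)$ in $y_{j+1},\dots,y_h$. So $|k_j|=O(L_{j+1}^{bd})$. By $(S_j)$, $\|(y_j-1)A_h\|_*=O(1/L_j)$. Hence
$$\|(w^\flat-1)A_h\|_*\le\sum_{1\le j<h}O(L_{j+1}^{bd-p})=O(1/T).$$
Combining this with (6.3) proves the lemma. ∎

### 6.3. End of the proof of Theorem A

Let $\nu_T=\sum_q(A_h)_q\,\sigma(q)^{-1}$. This is the probability measure on $N$ obtained by pushing $A_h$ forward under $g\mapsto g\,\sigma(gN)^{-1}$. For $n\in N$,
$$\|(n-1)\nu_T\|\le\|(n-1)A_h\|_*.\tag{6.5}$$

A sample from $\nu_{2T}$ has the form $g\,\sigma(gN)^{-1}$ with $g=Xy_1^{a_1}\cdots y_h^{a_h}$. Here $X$ has law $P^{2T}$ and $0\le a_j\le L_j^2$, where $L_j$ still refers to $T$. By Markov's inequality, $|X|\le T^2$ with probability $1-O(1/T)$.

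On this event, $g$ is represented by a word with at most $T^2$ letters from $\Sigma$ and $O(L_j^2)$ letters $y_j^{\pm1}$. Its image in $G/G_{j-1}$ has length $O(L_j^2)$, so its $j$-th coordinate is $O(L_j^{2d})$. Since $b=2d+1$, the element $g\,\sigma(gN)^{-1}$ is represented by an $h$-word once $T$ is large. Lemma 9 and (6.5) give
$$\|\nu_{2T}\nu_T-\nu_T\|=O(1/T).$$

The operators $\nu_{2^jT}\cdots\nu_{2T}\nu_T$ therefore converge in norm as $j\to\infty$, and their limit $\Pi$ satisfies $\|\Pi-\nu_T\|=O(1/T)$. Since $G$ is amenable, $\|\nu_T\|=1$. So $\Pi\ne0$ for large $T$.

For fixed $n\in N$, (6.1) and (6.5) give $\|(n-1)\nu_{2^jT}\|\to0$. Hence $n\Pi=\Pi$. Thus $L^2(G)$ contains a non-zero $N$-invariant vector, and $N$ is compact. As $G/N$ is finitely generated and nilpotent, $G$ has polynomial growth. This completes the proof of Theorem A. ∎
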